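\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\soft}{\mathrm{softmax}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\slog}{\mathrm{slog}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathcal{E}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\Accel}{\textsc{Accelerate}}
\newcommand{\Sample}{\textsc{Sample}}

\title{Recursive Sparsification for Accelerating $\ell_\infty$ Regression\\
and Approximate Maximum Flow in $\tO(m+n/\eps)$ Time}
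\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $n\times m$ matrix with at most $c$ nonzero entries per column. We give a randomized
algorithm that minimizes $\norm{Ax-b}_\infty$ over $[-1,1]^m$ to additive error $\eps$ in time
$\tO(mc+nc\norm{A}_\infty/\eps)$. For $m\ge n$, the coefficient of $c\norm{A}_\infty/\eps$ is $m$ in
the algorithm of Sherman, and up to $\sqrt{mn}$ in that of Sidford and Tian. In our bound it does not
depend on the number of variables. As a consequence, an $\eps$-approximate maximum flow in a
capacitated undirected graph with $m$ edges and $n$ vertices can be found in time $\tO(m+n/\eps)$,
improving on their bound of $\tO(m+\sqrt{mn}/\eps)$.

The algorithm smooths the dual problem with a barrier and reduces it to polylogarithmically many
problems with $\tO(n\norm{A}_\infty/\eps)$ columns. These are solved by an accelerated method in
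which each long step consists of two half steps on a sparsifier.
\end{abstract}

\section{Introduction}

This paper concerns the following problem, which includes linear programming over a bounded domain
and underlies the nearly-linear time algorithms for undirected maximum flow.

\begin{definition}[Box-constrained $\ell_\infty$ regression]\label{def:reg}
The input is $A\in\R^{n\times m}$, $b\in\R^n$ and $\eps>0$. The task is to output $x\in[-1,1]^m$ with
\[
\norm{Ax-b}_\infty\le\min_{x'\in[-1,1]^m}\norm{Ax'-b}_\infty+\eps .
\]
\end{definition}

Write $\norm{A}_\infty$ for the largest $\ell_1$ norm of a row, and $c$ for the largest number of
nonzero entries in a column. Sherman~\cite{She17} solved the problem in time
$\tO(\nnz(A)\norm{A}_\infty/\eps)$. Sidford and Tian~\cite[Theorem~1.2]{ST18} used coordinate descent
to obtain
\begin{equation}\label{eq:st}
\tO\left(mc+\frac{\bigl(\min(m,n)+\sqrt{m\min(n,s)}\bigr)\,c\norm{A}_\infty}{\eps}\right),
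\end{equation}
where $s$ is the squared $\ell_2$ norm of a minimizer. We show that the square root term in
\eqref{eq:st} can be deleted.

\subsection{Regression results}

\begin{theorem}[Main theorem]\label{thm:main}
Box-constrained $\ell_\infty$ regression can be solved with high probability in time
\[
\tO\left(mc+\frac{nc\norm{A}_\infty}{\eps}\right).
\]
More precisely, the time is $\tO\bigl(mc+c\sqrt{nW\norm{A}_\infty}/\eps\bigr)$, where
$W=\sum_j\norm{A_{:j}}_\infty\le n\norm{A}_\infty$.
\end{theorem}

Using \cite{She17} when $m<n$, we get $\tO(mc+\min(m,n)c\norm{A}_\infty/\eps)$ in all cases. For $m\ge n$
and $s\ge n$, the second term of \eqref{eq:st} shrinks by a factor of $\sqrt{m/n}$. For example, take
$c,\norm{A}_\infty=O(1)$, $m=s=n^{3/2}$ and $\eps=n^{-1/2}$. Then \cite{She17} takes time $\tO(n^2)$,
\cite{ST18} takes $\tO(n^{7/4})$, and we take $\tO(n^{3/2})$, which is nearly linear in the input size.

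The refined bound also improves the dependence on $c$ for some matrices. If each column has $c$
nonzero entries of comparable magnitude, then $W=O(n\norm{A}_\infty/c)$, and the time is
$\tO(mc+n\sqrt c\,\norm{A}_\infty/\eps)$. We do not know whether this holds for every matrix. We also
prove no lower bound, although for $c=\tO(1)$ a polynomial improvement of the term $n/\eps$ would beat
\cite{She17} on square sparse matrices. Our polylogarithmic factors are large and have not been
optimized.

\subsection{Maximum flow results}

An $\eps$-approximate maximum flow is a feasible flow whose value is at least $1-\eps$ times the
optimum.

\begin{theorem}[Approximate maximum flow]\label{thm:flow}
In an undirected graph with $n$ vertices, $m$ edges and polynomially bounded integer capacities, an
$\eps$-approximate maximum flow can be found with high probability in time $\tO(m+n/\eps)$.
\end{theorem}

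The running time is $\tO(m)$ whenever $\eps\ge n/m$. Earlier bounds give $\tO(m)$ when
$\eps\ge\sqrt{n/m}$~\cite{ST18} or $m\ge n^{3/2}$~\cite{BLL21}. Exact maximum flow can now be computed in
time $m^{1+o(1)}$~\cite{CKL22,LW26}, so against those algorithms Theorem~\ref{thm:flow} saves at most a
subpolynomial factor. They are specific to graphs and do not apply to Definition~\ref{def:reg}.

\subsection{Previous work}

\noindent{\bf First-order methods for $\ell_\infty$ regression.}
Smoothing~\cite{Nes05} needs either $\eps^{-2}$ iterations or a factor polynomial in the dimension.
Sherman~\cite{She17} removed this obstacle, and Jambulapati and Tian~\cite{JT23} sharpened his
logarithmic factors. For games over a simplex or a Euclidean ball there are variance-reduced coordinate
methods~\cite{CJST20}, and methods using $\tO(\eps^{-2/3})$ matrix-vector products~\cite{KOS26}.
Enclosing the box in a ball costs a factor of $\sqrt m$ in accuracy. Interior point methods such
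as~\cite{BLL21} depend only logarithmically on $\eps$ and are preferable when $\eps$ is tiny, but their
cost is at least quadratic in the dimension even for sparse $A$.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
{\bf Reference}&{\bf Method}&{\bf Regression}&{\bf Undirected flow}\\ \hline\hline
\cite{She13,KLOS14,Pen16}&Gradient descent&$mc/\eps^2$&$m/\eps^2$\\ \hline
\cite{She17,JT23,Vau26}&Area convexity&$mc/\eps$&$m/\eps$\\ \hline
\cite{ST18}&Coordinate descent&$mc+\sqrt{mn}\,c/\eps$&$m+\sqrt{mn}/\eps$\\ \hline
This paper&Recursive sparsification&$mc+nc/\eps$&$m+n/\eps$\\ \hline
\end{tabular}
\caption{Worst-case running times of first-order methods up to polylogarithmic factors, for $m\ge n$
and $\norm{A}_\infty=1$. For flows, \cite{ST18} also obtains $m+(n+\sqrt{ns})/\eps$.}
\end{table}

\noindent{\bf Sparsification.}
For least squares, Agarwal et al.~\cite{AKK20} combined leverage scores with acceleration to remove the
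number of summands from the leading term. Theorem~\ref{thm:main} is a counterpart for a nonsmooth
problem. The sample size $n/\eps$ comes from flows. If an $\eps$ fraction of the maximum flow is missing,
the residual graph is $O(1/\eps)$-balanced and has a cut sparsifier of that
size~\cite{KL02,CCPS21,GHRS25}. Sample sizes linear in the imbalance are also known for logistic
regression~\cite{MO24}. Our sampling lemma follows the iterated covering argument with multiscale weights
of Jambulapati, Lee, Liu and Sidford~\cite{JLLS24}. Their theorem treats nearly symmetric losses and spends
time $n^\omega$ on the weights, so we prove the version that we need.

\medskip\noindent{\bf Other ingredients.}
Alternating sparsification and acceleration goes back to Laplacian solvers~\cite{ST04}. We use
accelerated proximal steps in the style of~\cite{Gul92,Nes05}, sampling around an exact gradient as
in~\cite{JZ13}, and a pull towards the snapshot point similar to that of~\cite{All17}. At the bottom of the
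recursion we use the local coordinate smoothness and dynamic sampling of~\cite{ST18}, with the step rule
of~\cite{SZ13}. Leave-one-out arguments were used to analyze row sampling in~\cite{CLM15}.

\subsection{Organization}
\begin{itemize}
\item {\bf Section~\ref{sec:overview}: Overview.} Notation and an outline of the method.
\item {\bf Section~\ref{sec:reg}: Regression.} The algorithm and the proof of Theorem~\ref{thm:main}.
\item {\bf Section~\ref{sec:flow}: Maximum Flow.} The proof of Theorem~\ref{thm:flow}.
\item {\bf Section~\ref{sec:sample}: Sampling.} The sampling lemma used in Section~\ref{sec:reg}.
\end{itemize}
Two scalar estimates and two routine subroutines are deferred to Appendix~\ref{app}.

\section{Overview}\label{sec:overview}

\subsection{Basic definitions}

\noindent{\bf General notation.}
We count operations on real numbers, including $\exp$, $\log$ and square roots. The notation $\tO$ hides
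powers of $\log(mn\norm{A}_\infty/\eps)$. We assume that $\eps\le\norm{A}_\infty$, since otherwise $x=0$ is a
solution, and that zero rows and columns have been deleted. The median of three numbers is $\med$.

\medskip\noindent{\bf Divergences.}
Let $\Delta$ be the simplex in $\R^n$ and $r(y)=\sum_iy_i\log y_i$. The point of $\Delta$ proportional to
$\exp(g)$ is $\soft(g)$. We write $\KL uv=\sum_iu_i\log(u_i/v_i)$ and $H(u,v)=\norm{\sqrt u-\sqrt v}_2$.
The function $H$ is a metric, $H^2\le2$, and $H^2$ is convex in each argument. We use the standard bounds
\begin{gather}
\tfrac14\norm{u-v}_1^2\le H^2(u,v)\le\KL uv\le\bigl(9+4\log(1/\min\nolimits_iv_i)\bigr)H^2(u,v),
\label{eq:hell}\\
\norm{\soft(g)-\soft(g')}_1^2\le2\,\KL{\soft(g)}{\soft(g')}\le\norm{g-g'}_\infty^2 .\label{eq:soft}
\end{gather}
The last bound in \eqref{eq:hell} holds because $x\log x-x+1$ is at most $9(\sqrt x-1)^2$ for $x\le4$, and
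at most $4(\sqrt x-1)^2\log x$ for $x\ge4$. If $\mu$ is a probability vector and $v'\in\Delta$ is
proportional to $\prod_kv_k^{\mu_k}$, then expanding the logarithms gives
\begin{equation}\label{eq:mix}
\sum_k\mu_k\KL u{v_k}=\KL u{v'}+\sum_k\mu_k\KL{v'}{v_k}.
\end{equation}

\noindent{\bf Parameters.}
Fix $N$ that exceeds a large absolute constant, $m$, $n$, and the scale $T$ of the top-level problem
(Definition~\ref{def:obj}). All recursive calls share the values
\[
L=\lceil\log_2N\rceil,\quad\zeta=2^{-L^3},\quad\lambda=L^{-3},\quad\gamma=L^{-15},\quad
\eta=\frac{\gamma}{40},\quad\theta_0=L^{-19},\quad T_0=L^{34}.
\]
Every implied constant, including the exponent in $N^{O(1)}$, is absolute.

\subsection{Overview of the algorithm}

\noindent{\bf Smoothing the dual.}
Suppose that $\norm{A}_\infty=1$. The dual problem is to minimize $b^\top y+\norm{A^\top y}_1$ over $\Delta$.
We replace each absolute value by a rescaled copy of $\phi(z)=|z|-\log(1+|z|)$, which amounts to putting a
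barrier on the box. The curvature of $\phi$ decays only quadratically, so columns far from their kinks still
receive noticeable leverage scores. The difficulty of such an objective is measured by its \emph{scale} $T$,
which is $\tO(1/\eps)$ at the top level.

\medskip\noindent{\bf Sampling columns.}
We keep a tangent of each summand exactly and sample the remainders. With $\tO(nT)$ columns, the sample
dominates the true remainder after a slight shrinking of the argument, up to a small multiple of $H^2$.

\medskip\noindent{\bf A recursion with almost no loss.}
An accelerated proximal step of length $\theta$ is a problem of scale $\theta T$. We replace it by two half
steps on a sample of $\tO(n\theta T)$ columns. Each level of this recursion costs $\tO(cnT)$ in total, so
losing even a constant factor per level would change the exponent of $\eps$. The sampled function
overestimates the true one by a small multiple of the gap between the function and its tangent. A very
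short, accurate proximal step gains exactly such a multiple, and so cancels the loss.

\medskip\noindent{\bf Finding good tangents.}
The short step must itself be computed with polylogarithmically many passes over its columns. Iterative
refinement does not achieve this directly, because $\phi$ grows only linearly. Instead each column keeps
its own point of tangency, and moves it slightly towards the solution of a sampled problem. Adding a
column to the sample can only pull that solution towards the column's point of tangency. This transfers
progress from the sampled columns to all columns.

\section{Minimizing $\norm{Ax-b}_\infty$ over the box}\label{sec:reg}

\subsection{Smoothed objectives and their sparse models}

The function $\phi(z)=|z|-\log(1+|z|)$ has $\phi'(z)=z/(1+|z|)$ and $\phi''(z)=(1+|z|)^{-2}$.

\begin{definition}[Objective]\label{def:obj}
An \emph{objective} is a function on $\Delta$ of the form
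\[
F(y)=b^\top y+\sum_{j}g_j(a_j^\top y),\qquad g_j(z)=\nu_j\,\phi\Bigl(\frac{z-o_j}{\nu_j}\Bigr),
\]
where $\nu_j>0$, $o_j\in\R$, and each \emph{column} $a_j\ne0$ has at most $c$ nonzero entries $a_{ij}$. It has
\emph{scale} $T$ and \emph{mass} $\vartheta$ if
\[
\sum_j\nu_j\le\vartheta,\qquad\sum_j\frac{a_{ij}^2}{\nu_j}\le\vartheta nT^2\ \text{ for all }i,\qquad
\norm{a_j}_\infty\le nT\nu_j\ \text{ for all }j .
\]
We write $u_F$ for the minimizer of $F+r$ over $\Delta$.
\end{definition}

All masses below are assumed to lie in $[1,2]$, which we verify in Theorem~\ref{thm:solve}. By
Cauchy--Schwarz,
\begin{equation}\label{eq:colsum}
\sum_j\norm{a_j}_2\le2nT .
\end{equation}
Objectives are closed under three operations.
\begin{itemize}
\item Adding an affine function changes neither the scale nor the mass.
\item Multiplying the $j$th summand by $\chi>0$ multiplies $a_j$, $o_j$ and $\nu_j$ by $\chi$.
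\item For $t\ge1$, $\theta>0$ and $y\in\Delta$, the \emph{restriction}
$F_{t,y,\theta}(w)=(t+\theta)F\bigl(\frac{ty+\theta w}{t+\theta}\bigr)$ has columns $\theta a_j$ and
parameters $(t+\theta)\nu_j$. It has scale $\theta T$ and mass $(t+\theta)\vartheta$.
\end{itemize}

Let $D_j(z;z')=g_j(z)-g_j(z')-g_j'(z')(z-z')$. An \emph{anchor} for column $j$ is a number $q_j$ in the
interval $\{a_j^\top y:y\in\Delta\}$. \emph{Anchoring at} $y$ means taking $q_j=a_j^\top y$ for all $j$. Given
anchors, put
\[
z_j(y)=a_j^\top y-q_j,\qquad f_j(z)=D_j(q_j+z;q_j),\qquad d_j=\nu_j+|q_j-o_j|,\qquad\beta_j=d_j/\nu_j .
\]
Then $F(y)=\ell(y)+\sum_jf_j(z_j(y))$ for an affine function $\ell\le F$. Each $f_j$ is convex and
$2$-Lipschitz, with unique minimum $f_j(0)=0$. Since $|z_j(y)|\le2\norm{a_j}_\infty$, we have $F-\ell\le8nT$.
The next lemma is proved in Appendix~\ref{app:huber}.

\begin{lemma}\label{lem:huber}
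Let $U_j(z)=z^2/(d_j+|z|)$. Then $U_j/(2\beta_j)\le f_j\le3U_j$. If $|z|\le d_j/2$, then also
$f_j(z)\le3U_j(z)/\beta_j$.
\end{lemma}

Given weights $\chi_j\ge0$, the \emph{model} of $F$ is the objective
\[
\tilde F(y)=\ell(y)+(1+2\gamma)\sum_j\chi_jf_j(z_j(y)).
\]
The weights come from the following lemma, proved in Section~\ref{sec:sample}.

\begin{lemma}[Sampling]\label{lem:sample}
Let $F$ have $m$ columns, scale $T\ge1$ and mass $\vartheta$. Fix anchors and a reference point
$v_0\in\Delta$. In time $\tO(c(m+nT))$, a randomized procedure \Sample\ computes numbers $p_j\in(0,1]$ and then
draws independent weights, with $\chi_j=1/p_j$ with probability $p_j$ and $\chi_j=0$ otherwise. The following
hold.
\begin{enumerate}
\item With probability $1-O(\zeta)$ the draw is \emph{admissible}. This means that the number of nonzero
weights is at most a fixed bound $\tO(nT)$, and that $\sum_j\chi_jg_j(a_j^\top y)$ has scale $T$ and mass
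$(1+\gamma)\vartheta$.
\item There is a random variable $\err\ge0$ with $\E\err\le N^{O(1)}\zeta$ such that, simultaneously for all
$y\in\Delta$,
\begin{equation}\label{eq:sample}
\sum_jf_j\bigl((1-\tfrac\gamma2)z_j(y)\bigr)\le\sum_j\chi_jf_j(z_j(y))+\frac\eta{10}H^2(y,v_0)+\err .
\end{equation}
\end{enumerate}
\end{lemma}

Admissibility can be checked in linear time. The algorithm consists of three mutually recursive
procedures, \Step, \Accel\ and \Solve. A call to $\Solve(F,T)$ or $\Accel(F,T)$ receives an objective of scale
$T$ and returns $\hat y\in\Delta$. We say that it has \emph{error} $\delta$ if $\E H^2(\hat y,u_F)\le\delta$.
Errors of subcalls are always conditional on their inputs, and we always take $\delta\ge\zeta$.

\subsection{Acceleration via recursive steps}

A \emph{state} is a triple $X=(t,y,v)$ with $t\ge1$, $y,v\in\Delta$ and $v>0$. For a comparison point
$u\in\Delta$, its potential is
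\[
\Psi_F(X)=tF(y)+\KL uv .
\]

\noindent{\bf Proximal steps.}
A \emph{proximal step of length $h$} from $X$ is computed as follows. Let
$G(w)=F_{t,y,h}(w)-w^\top\log v$ and $\hat w=\Solve(G,hT)$. Return $w_0$ and $X_0=(t_0,y_0,v_0)$, where
\[
w_0=\soft(-\nabla G(\hat w)),\quad t_0=t+h,\quad y_0=\frac{ty+hw_0}{t_0},\quad v_0=\soft(-\nabla G(w_0)).
\]

\begin{lemma}\label{lem:prox}
Let $\ell$ be the tangent of $F$ at $y_0$. For every $u\in\Delta$,
\[
\Psi_F(X_0)\le\Psi_F(X)+h\ell(u)-\KL{w_0}v+\KL{w_0}{v_0}.
\]
If the call to \Solve\ has error $\delta$, then $\E\,\KL{w_0}{v_0}\le N^{O(1)}\delta$.
\end{lemma}

\begin{proof}
We have $t_0F(y_0)=t\ell(y)+h\ell(w_0)\le tF(y)+h\ell(w_0)$. Since $v_0$ is proportional to
$v\exp(-h\nabla F(y_0))$,
\[
\KL u{v_0}-\KL uv=h(\ell(u)-\ell(w_0))+\KL{w_0}{v_0}-\KL{w_0}v .
\]
Adding these proves the first claim. The Hessian of $G$ is positive semidefinite, with diagonal entries at
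most $2n(hT)^2$. So $\nabla G$ is $N^{O(1)}$-Lipschitz from $\ell_1$ to $\ell_\infty$. Since
$u_G=\soft(-\nabla G(u_G))$, \eqref{eq:soft} gives $\norm{w_0-\hat w}_1\le N^{O(1)}\norm{\hat w-u_G}_1$ and
$\KL{w_0}{v_0}\le N^{O(1)}\norm{w_0-\hat w}_1^2$. Now use \eqref{eq:hell}.
\end{proof}

\noindent{\bf Long steps.}
The procedure $\Step(F,T,X,\theta)$ requires $t+2\theta\le1+\gamma$. It returns a direction $w\in\Delta$ and a
state $X'=(t',y',v')$ with $t'=t+\theta$ and $t'y'=ty+\theta w$. Its \emph{size} is $\theta T$. It has
\emph{error} $\delta$ if for every fixed $u\in\Delta$,
\begin{equation}\label{eq:step}
\E\bigl[\Psi_F(X')+\eta H^2(w,v)\bigr]\le\Psi_F(X)+\theta F(u)+\delta .
\end{equation}
If $\theta T\le T_0$, it returns the result of a proximal step of length $\theta$. Otherwise it does the
following.
\begin{enumerate}
\item Take a proximal step of length $2\gamma\theta$, obtaining $w_0$ and $X_0$.
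\item Let $\bar\theta=\frac{1-2\gamma}{1-\gamma}\theta$. Run \Sample\ on $F_{t_0,y_0,\bar\theta}$ with scale
$\bar\theta T$, anchored at $y_0$, with reference point $v_0$. If the draw is not admissible, set $\chi=0$. Let
$\tilde F$ be the model of $F$ anchored at $y_0$ with these weights.
\item Compute $(w_1,X_1)=\Step(\tilde F,T,X_0,\theta/2)$, and then $(w_2,X_2)=\Step(\tilde F,T,X_1,\theta/2)$.
\item Write $X_k=(t_k,y_k,v_k)$ and $(\mu_0,\mu_1,\mu_2)=(\gamma,2\gamma,1-3\gamma)$. Define $X'$ by
\[
t'=\sum_k\mu_kt_k,\qquad t'y'=\sum_k\mu_kt_ky_k,\qquad v'\propto\prod_kv_k^{\mu_k}.
\]
Return $X'$ and $w=2\gamma w_0+(1-2\gamma)\bar w$, where
$\bar w=\frac{(1-\gamma)w_1+(1-3\gamma)w_2}{2-4\gamma}$.
\end{enumerate}
Substitution shows that $t'=t+\theta$ and $t'y'=ty+\theta w$, and that both subcalls meet the requirement on
$t$. Put $\bar t=t_0+\bar\theta\le1+\gamma$. Undoing the restriction in the admissibility conditions shows that
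$\tilde F$ has scale $T$ and mass $(1+2\gamma)(1+\gamma)\bar t^{\,2}\vartheta\le(1+6\gamma)\vartheta$.

\begin{lemma}\label{lem:step}
If the subcalls of \Step\ have error $\delta$, then \Step\ has error $N^{O(1)}\delta$.
\end{lemma}

\begin{proof}
For $\theta T\le T_0$ this follows from Lemma~\ref{lem:prox} and $\ell\le F$. So suppose that $\theta T>T_0$.
Below, $\ell$, $f_j$ and $z_j$ refer to $F$ anchored at $y_0$. In particular $\tilde F(y_0)=\ell(y_0)=F(y_0)$.

\emph{Returning from the model to $F$.}
Let $\bar y=y_0+(\bar\theta/\bar t)(\bar w-y_0)$. Then
\[
t'=\gamma t_0+(1-\gamma)\bar t,\qquad(1-\gamma)\bar t\bar y=\mu_1t_1y_1+\mu_2t_2y_2,\qquad
y'-y_0=\Bigl(1-\frac{\gamma t_0}{t'}\Bigr)(\bar y-y_0).
\]
The last coefficient is at most $1-\gamma/2$, and $t'\le\bar t$. The $j$th remainder of the restriction at the
point $\bar w$ equals $\bar tf_j(z_j(\bar y))$. So \eqref{eq:sample}, applied at $\bar w$, gives
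\[
t'\sum_jf_j(z_j(y'))\le\bar t\sum_j\chi_jf_j(z_j(\bar y))+\frac\eta{10}H^2(\bar w,v_0)+\err .
\]
Resetting $\chi$ to zero increases $\err$ by $N^{O(1)}$ on an event of probability $O(\zeta)$, so we still have
$\E\err\le N^{O(1)}\zeta$. Add $t'\ell(y')=\gamma t_0\ell(y_0)+(1-\gamma)\bar t\ell(\bar y)$ to both sides. Using
$(1-\gamma)(1+2\gamma)\ge1$ and convexity of $\tilde F$, we get
\[
t'F(y')\le\sum_k\mu_kt_k\tilde F(y_k)+\frac\eta{10}H^2(\bar w,v_0)+\err .
\]
By the triangle inequality, $\sum_k\mu_k\KL{v'}{v_k}\ge\frac\gamma2H^2(v_0,v_1)$. Hence \eqref{eq:mix} yields
\begin{equation}\label{eq:back}
\Psi_F(X')\le\sum_k\mu_k\Psi_{\tilde F}(X_k)-\frac\gamma2H^2(v_0,v_1)+\frac\eta{10}H^2(\bar w,v_0)+\err .
\end{equation}

\emph{Cancelling the overestimate.}
Let $H_1=H(w_1,v_0)$ and $H_2=H(w_2,v_1)$. Conditioned on $X_0$ and $\chi$, the guarantees of the two subcalls
give
\[
\E\Bigl[\sum_k\mu_k\Psi_{\tilde F}(X_k)+(1-3\gamma)\eta(H_1^2+H_2^2)\Bigr]
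\le\Psi_F(X_0)+(1-2\gamma)\theta\tilde F(u)+2\delta .
\]
Conditioned on $X_0$ alone we have $\E\chi_j\le1$, so $\E\tilde F(u)\le F(u)+2\gamma(F(u)-\ell(u))$. Therefore
\[
2\gamma\theta\,\ell(u)+(1-2\gamma)\theta\,\E\tilde F(u)\le\theta F(u).
\]
Combining these bounds with \eqref{eq:back} and Lemma~\ref{lem:prox},
\begin{multline}\label{eq:gain}
\E\Bigl[\Psi_F(X')+H^2(w_0,v)+\frac\gamma2H^2(v_0,v_1)+\frac{3\eta}4(H_1^2+H_2^2)
-\frac\eta{10}H^2(\bar w,v_0)\Bigr]\\
\le\Psi_F(X)+\theta F(u)+N^{O(1)}\delta .
\end{multline}

\emph{Paying for the distances.}
Let $H_0=H(v,w_0)+H(w_0,v_0)+H(v_0,v_1)$. For $k=1,2$, both $H^2(w_k,v)$ and $H^2(w_k,v_0)$ are at most
$(H_k+H_0)^2\le\frac54H_k^2+5H_0^2$. The coefficients of $w_1$ and $w_2$ in $w$ are at most $\frac12$. By
convexity of $H^2$,
\[
\eta H^2(w,v)+\frac\eta{10}H^2(\bar w,v_0)
\le\Bigl(\frac58+\frac18\Bigr)\eta(H_1^2+H_2^2)+\frac{11}2\eta H_0^2 .
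\]
The last term is at most $\frac\gamma2\bigl(H^2(v,w_0)+H^2(w_0,v_0)+H^2(v_0,v_1)\bigr)$, and
$\E H^2(w_0,v_0)\le N^{O(1)}\delta$ by Lemma~\ref{lem:prox}. So \eqref{eq:gain} implies \eqref{eq:step} with
error $N^{O(1)}\delta$.
\end{proof}

\noindent{\bf Linear convergence.}
The procedure $\Accel(F,T)$ starts with $y=\soft(-b)$ and $v$ uniform. It repeats the following $L^{23}$ times
and returns $y$.
\begin{enumerate}
\item Let $\tilde v=(1-\zeta)v+\frac\zeta n\mathbf 1$ and $F'(w)=F(w)+w^\top\log\tilde v$.
\item Compute $(w,(1+\theta_0,y',v'))=\Step(F',T,(1,y,\tilde v),\theta_0)$.
\item Replace $(y,v)$ by $(y',v^+)$, where $v^+\propto(v'\tilde v^{\theta_0})^{1/(1+\theta_0)}$.
\end{enumerate}

\begin{lemma}\label{lem:accel}
If the calls to \Step\ have error $\delta$, then \Accel\ has error $N^{O(1)}\delta$.
\end{lemma}

\begin{proof}
Let $u=u_F$ and $Q=F+r=F'+\KL\cdot{\tilde v}$. By convexity, \eqref{eq:hell}, and $\theta_0\cdot O(L^3)\le\eta$,
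\[
(1+\theta_0)\KL{y'}{\tilde v}\le\KL y{\tilde v}+\theta_0\KL w{\tilde v}\le\KL y{\tilde v}+\eta H^2(w,\tilde v).
\]
Adding this to \eqref{eq:step} gives
\[
\E\bigl[(1+\theta_0)Q(y')+\KL u{v'}+\theta_0\KL u{\tilde v}\bigr]\le Q(y)+\KL u{\tilde v}+\theta_0Q(u)+\delta .
\]
Put $P(y,v)=Q(y)-Q(u)+\KL uv$. By \eqref{eq:mix} and $\KL u{\tilde v}\le\KL uv+2\zeta$, we obtain
$(1+\theta_0)\E P(y',v^+)\le P(y,v)+3\delta$. The starting point minimizes $b^\top y+r(y)$, so initially
$P\le4nT+\log n$ by \eqref{eq:colsum}. As $\theta_0L^{23}=L^4$, the final value satisfies
$\E P\le N^{O(1)}\delta$. Finally, $H^2(y,u)\le\KL yu\le Q(y)-Q(u)\le P(y,v)$.
\end{proof}

\subsection{Constructing the subproblem solver}

For $T\le T_0$, the procedure $\Solve(F,T)$ is coordinate descent, analyzed in Appendix~\ref{app:base}.

\begin{lemma}\label{lem:base}
If $F$ has $m$ columns and scale $T\le T_0$, then a point $\hat y$ with $\E H^2(\hat y,u_F)\le\zeta$ can be found
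in time $\tO(c(m+nT)+n)$.
\end{lemma}

For $T>T_0$, it starts with $v$ uniform and $q_j=a_j^\top v$. It repeats the following $L^9$ times and returns
$v$.
\begin{enumerate}
\item Run \Sample\ on $F$ with anchors $q_j$ and reference point $v$, and form the model $\tilde F$.
\item If the draw is admissible, let $\hat y=\Accel(\tilde F,T)$. Otherwise let $\hat y=v$.
\item Replace $v$ by $\hat y$, and each $q_j$ by $q_j+\lambda\,\med(-d_j,z_j(\hat y),d_j)$.
\end{enumerate}
The new $q_j$ lies between the old one and $a_j^\top\hat y$, so it is again an anchor.

We measure the quality of an anchor as follows. Let $D$ be the Bregman divergence of $\phi$, and let
$\slog(x)=\mathrm{sign}(x)\log(1+|x|)$. For a target $x^*\in\R$, define
\[
S(x)=D(x;x^*)+D(x^*;x),\qquad R(x)=S(x)\bigl(1+|\slog(x)-\slog(x^*)|\bigr).
\]
The next lemma describes one update of one anchor. It is proved in Appendix~\ref{app:scalar}.

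\begin{lemma}\label{lem:scalar}
Let $x,x^*,p,\hat p$ lie in an interval of length $N^3$, and let $p_1,p_2$ lie between $x$ and $p$. Put
$\beta=1+|x|$ and $x'=x+\lambda\,\med(-\beta,\hat p-x,\beta)$. For an absolute constant $C$,
\[
R(x')\le\Bigl(1-\frac\lambda{CL}\Bigr)R(x)
+CL\Bigl[\lambda^2\min\Bigl(1,\frac{(p-x)^2}{\beta^2}\Bigr)+D(x^*;p_1)+D(p_2;x^*)\Bigr]+N^C(p-\hat p)^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:solve}
If the calls to \Accel\ have error $\delta$, then \Solve\ has error $N^{O(1)}\delta$.
\end{lemma}

\begin{proof}
Let $u=u_F$ and $Q=F+r$. For column $j$ we use the normalized coordinate $z\mapsto(z-o_j)/\nu_j$, in which its
possible anchors form an interval of length at most $2nT\le N^3$. Let $x_j$ and $x_j^*$ be the normalized
values of $q_j$ and $a_j^\top u$, and let $R_j$ be the function $R$ with target $x_j^*$. Define
\[
\Phi=H^2(v,u)+\sum_j\nu_jR_j(x_j)\ \ge\ H^2(v,u)+\sum_j\bigl[D_j(q_j;a_j^\top u)+D_j(a_j^\top u;q_j)\bigr].
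\]
Initially $\Phi\le N^{O(1)}$. It therefore suffices to show that one round produces a value $\Phi'$ with
\begin{equation}\label{eq:contract}
\E\Phi'\le(1-L^{-5})\Phi+N^{O(1)}\delta .
\end{equation}
Let $\tilde y$ be the exact minimizer of $\tilde Q=\tilde F+r$, whether or not the draw is admissible. Then
$\E H^2(\hat y,\tilde y)=O(\delta)$. Write $\tilde z_j=z_j(\tilde y)$ and $\varrho=1-\gamma/2$, and define
\[
Y_0=\sum_j\chi_jf_j(\tilde z_j),\qquad Y_1=\sum_j\chi_jD_j(a_j^\top u;a_j^\top\tilde y),\qquad
Y_2=\sum_jD_j(q_j+\varrho\tilde z_j;a_j^\top u).
\]

\emph{Quality of the sampled solution.}
Let $\psi_j$ be the tangent line of $f_j$ at $z_j(u)$. Then $Y_2=\sum_j(f_j-\psi_j)(\varrho\tilde z_j)$ and
$-\sum_j\psi_j(0)=\sum_jD_j(q_j;a_j^\top u)\le\Phi$. Also
$\psi_j(\varrho z)=\varrho\psi_j(z)+\frac\gamma2\psi_j(0)$. Substitute these into \eqref{eq:sample} at
$\tilde y$ and divide by $\varrho$:
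\[
\sum_j\psi_j(\tilde z_j)\le(1+\gamma)Y_0-Y_2+\gamma\Phi+\frac\gamma{200}H^2(\tilde y,v)+2\err .
\]
Since $\nabla Q(u)$ is a multiple of $\mathbf 1$, we have $\ell(y)+r(y)+\sum_j\psi_j(z_j(y))=Q(u)+\KL yu$ for all
$y\in\Delta$. Hence
\[
\tilde Q(\tilde y)\ge Q(u)+H^2(\tilde y,u)+\gamma Y_0+Y_2-\gamma\Phi-\frac\gamma{200}H^2(\tilde y,v)-2\err .
\]
Optimality of $\tilde y$ gives $\tilde Q(u)-\tilde Q(\tilde y)\ge Y_1$. Moreover,
$\E\tilde Q(u)=Q(u)+2\gamma\sum_jf_j(z_j(u))\le Q(u)+2\gamma\Phi$, and
$H^2(\tilde y,v)\le2H^2(\tilde y,u)+2\Phi$. Together these give
\begin{equation}\label{eq:three}
\E\bigl[\gamma Y_0+Y_1+Y_2+\tfrac12H^2(\tilde y,u)\bigr]\le4\gamma\Phi+N^{O(1)}\zeta .
\end{equation}
By Lemma~\ref{lem:huber}, $\nu_j\min(1,\tilde z_j^2/d_j^2)\le16f_j(\varrho\tilde z_j)$. So \eqref{eq:sample} and
\eqref{eq:three} also give
\begin{equation}\label{eq:second}
\E\sum_j\nu_j\min(1,\tilde z_j^2/d_j^2)\le O(\Phi)+N^{O(1)}\zeta .
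\end{equation}

\emph{From sampled columns to all columns.}
Let $\tilde y^{(j)}$ be the minimizer obtained when $\chi_j$ is reset to $1/p_j$ and the other weights are kept.
Given the sampling probabilities the weights are independent, so
\begin{equation}\label{eq:loo}
\E Y_1=\E\sum_jD_j(a_j^\top u;a_j^\top\tilde y^{(j)}).
\end{equation}
We claim that $z_j(\tilde y^{(j)})$ lies between $0$ and $\tilde z_j$. The function
$\Theta(z)=\min\{\tilde Q(y):z_j(y)=z\}$ is convex on an interval containing $0$, and has the unique minimizer
$\tilde z_j$. The point $z_j(\tilde y^{(j)})$ minimizes $\Theta$ plus a nonnegative multiple of $f_j$. From any
point outside the segment between $0$ and $\tilde z_j$, moving towards the segment strictly decreases both
$\Theta$ and $f_j$. This proves the claim.

Apply Lemma~\ref{lem:scalar} to each column. Its points $p$, $\hat p$, $p_1$, $p_2$ are the normalized values of
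$a_j^\top\tilde y$, $a_j^\top\hat y$, $a_j^\top\tilde y^{(j)}$ and $q_j+\varrho\tilde z_j$, respectively. Note that
$|p-\hat p|\le nT\norm{\tilde y-\hat y}_1$. Multiply by $\nu_j$, sum over $j$, and add
$H^2(\hat y,u)\le2H^2(\tilde y,u)+2H^2(\hat y,\tilde y)$. By \eqref{eq:three}--\eqref{eq:loo},
\[
\E\Phi'\le\Bigl(1-\frac\lambda{CL}+O(L)(\lambda^2+\gamma)\Bigr)\Phi+N^{O(1)}\delta .
\]
Since $\lambda/L=L^{-4}$ and $L(\lambda^2+\gamma)=O(L^{-5})$, this proves \eqref{eq:contract}.
\end{proof}

\subsection{Putting it all together}

\begin{theorem}\label{thm:solve}
Let $F$ have $m$ columns, scale $T$ and mass $1$. Then $\Solve(F,T)$ runs in time $\tO(c(m+nT)+n)$ and has error
at most $N^{-L}$.
\end{theorem}

\begin{proof}
Define the size of a call to \Solve\ or \Accel\ to be its scale. Sizes never increase along a chain of nested
calls, and they drop by a factor of at least two in every three calls. So the recursion has depth $O(L)$. Each
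nested call multiplies the mass by at most $1+6\gamma$, so all masses are at most $2$. By Lemmas~\ref{lem:step},
\ref{lem:accel}, \ref{lem:base} and~\ref{lem:solve}, the error at the top is $N^{O(L)}\zeta\le N^{-L}$.

For the running time, consider a call to \Step\ of size $s$. We have $s\ge1$. Its objective is a model that was
sampled at scale at most $s/\theta_0$, so it has $\tO(ns)$ columns. Charge to this call all the work inside it,
except for the work inside nested calls to \Step. The charged work consists of $\tO(1)$ passes over the columns,
runs of \Sample\ at scale at most $s$, and uses of Lemma~\ref{lem:base}. It takes time $\tO(cns)$.

The calls to \Step\ directly nested in this one are its two half steps and those made through its proximal step.
Their total size is at most
\[
2\cdot\frac s2+L^9\cdot L^{23}\cdot\theta_0\cdot2\gamma s=\Bigl(1+\frac2{L^2}\Bigr)s .
\]
The outermost calls to \Step\ have total size at most $L^{13}T$. Hence each of the $O(L)$ generations has total
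size $O(L^{13}T)$, and the total charged work is $\tO(cnT)$. The remaining work belongs to the top-level call and
takes time $\tO(c(m+nT)+n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Append $-A$ and $-b$ to $A$ and $b$, so that the function to minimize becomes $\max_i(Ax-b)_i$. This doubles $n$
and $c$, and preserves $W$ and $\norm{A}_\infty$. Put $K=2(1+\log n)/\eps$ and $\nu_j=\norm{A_{:j}}_\infty/W$, and
let
\[
F(y)=Kb^\top y+\sum_j\nu_j\,\phi\bigl(KA_{:j}^\top y/\nu_j\bigr),\qquad T=K\sqrt{W\norm{A}_\infty/n}.
\]
We have $\sum_j\nu_j=1$ and $\sum_jK^2A_{ij}^2/\nu_j\le K^2W\norm{A}_\infty=nT^2$. Also
$K\norm{A_{:j}}_\infty/\nu_j=KW\le nT$. So $F$ has scale $T$ and mass $1$. Let $N$ be a large constant times
$\max(m,n,K\norm{A}_\infty)$.

Define $x(y)\in[-1,1]^m$ by $x_j(y)=-\phi'(KA_{:j}^\top y/\nu_j)$, and let $u=u_F$. Since
$\nabla F(y)=K(b-Ax(y))$, we have $u=\soft(K(Ax(u)-b))$. It follows that
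\[
\max_i(Ax(u)-b)_i\le u^\top(Ax(u)-b)+\frac{\log n}K .
\]
Since $|z|-z\phi'(z)\le1$, we also have $u^\top Ax(u)\le-\norm{A^\top u}_1+1/K\le u^\top Ax'+1/K$ for every $x'$
in the box. Thus $x(u)$ is optimal up to $\eps/2$.

We output $x(\hat y)$ for $\hat y=\Solve(F,T)$. By Markov's inequality, $H(\hat y,u)\le N^{-4}$ with probability
at least $1-N^{8-L}$. In that case
$\norm{Ax(\hat y)-Ax(u)}_\infty\le\norm{A}_\infty\,nT\norm{\hat y-u}_1\le\eps/2$. The running time follows from
Theorem~\ref{thm:solve}, since $n\le mc$ and $nT=K\sqrt{nW\norm{A}_\infty}$.
\end{proof}

\section{Application to Maximum Flow}\label{sec:flow}

Let $B$ be the incidence matrix of a connected graph and $U$ its diagonal matrix of capacities. For a demand
vector $d$, let $\OPT_d=\min\{\norm{U^{-1}f}_\infty:Bf=d\}$. We use the reduction of Sherman~\cite{She13} with the
following result.

\begin{theorem}[{\cite{Pen16}; see \cite[Theorem~4.2]{ST18} for the properties of $A$}]\label{thm:peng}
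In time $\tO(m)$ one can construct, with high probability, a matrix $R$ and a number $\alpha=\tO(1)$ such that
$\norm{Rd}_\infty\le\OPT_d\le\alpha\norm{Rd}_\infty$ for all demands $d$. The matrix $A=\alpha RBU$ has $O(n)$ rows
and $\tO(1)$ nonzero entries per column, and $\norm{A}_\infty=\tO(1)$. Both $A$ and any product $Rd$ can be computed
in time $\tO(m)$. In the same time, any demand $d$ can be routed with congestion at most $2\,\OPT_d$, with high
probability.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $d$ be the unit demand from the source to the sink. For a guess $\mu>0$, apply Theorem~\ref{thm:main} to $A$
and $b=\alpha Rd/\mu$, in time $\tO(m+n/\eps)$. Accept $\mu$ if the output satisfies $\norm{Ax-b}_\infty\le\eps$. If
$\mu\ge\OPT_d$, the regression problem has optimal value zero, so $\mu$ is accepted.

For an accepted $\mu$, the flow $f=\mu Ux$ has congestion at most $\mu$, and $\OPT_{d-Bf}\le\eps\mu$. Routing the
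remainder by Theorem~\ref{thm:peng} gives a routing of $d$ with congestion at most $(1+2\eps)\mu$. Binary search on
$[\norm{Rd}_\infty,\alpha\norm{Rd}_\infty]$ finds an accepted $\mu\le(1+\eps)\OPT_d$ with $\tO(1)$ guesses. Dividing
the resulting flow by its congestion gives a $3\eps$-approximate maximum flow. Now rescale $\eps$.
\end{proof}

\section{Sampling $\tO(nT)$ Columns}\label{sec:sample}

This section proves Lemma~\ref{lem:sample}. Put $\rho=\eta/10=\gamma/400$, and define
\[
h_j=\frac{U_j}{\max(\beta_j,T)},\qquad B_j=\med(T,\beta_j,4nT).
\]
Lemma~\ref{lem:huber} gives
\begin{equation}\label{eq:sandwich}
\tfrac12h_j(z)\le f_j(z)\le3B_jh_j(z)\qquad\text{for }|z|\le2\norm{a_j}_\infty .
\end{equation}
When $\beta_j>4nT$ this uses the last claim of that lemma, as then $|z|\le2nT\nu_j\le d_j/2$. The function $h_j$ is
even and increasing in $|z|$, while $h_j(z)/z^2$ is decreasing in $|z|$. Hence $\sqrt{h_j}$ is subadditive. Also
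$B_jh_j(z)\le U_j(z)\le|z|$.

Let $\bar a_j=(a_j,z_j(v_0))$ and $\xi(y)=(y-v_0,1)$ in $\R^{n+1}$, so that $z_j(y)=\bar a_j^\top\xi(y)$.

\subsection{The sampling probabilities}

A \emph{resolution} is a power of two $s\in[\zeta,2^{14}nT]$. There are $I=O(L^3)$ of them. For each resolution,
start with $\sigma_j=(4+s)\norm{a_j}_2$ and run $J=\lceil\log_2(1+4/s)\rceil+1$ rounds of the following.
\begin{enumerate}
\item Let $\omega_j=h_j(\sigma_j)/\sigma_j^2$ and
\[
M=\mathrm{diag}\Bigl(\frac1{v_{0,1}+s},\dots,\frac1{v_{0,n}+s},\frac s8\Bigr)+\sum_j\omega_j\bar a_j\bar a_j^\top .
\]
\item Compute estimates $\hat k_j\in[k_j,2k_j]$ of $k_j=\bar a_j^\top M^{-1}\bar a_j$.
\item Replace $\sigma_j$ by $\min\bigl(\sigma_j,\max(s\norm{a_j}_2,(s\hat k_j)^{1/2})\bigr)$.
\end{enumerate}
Let $\sigma_j(s)$ be the final value. With $\Lambda$ a sufficiently large power of $L$, set
\[
\pi_j=\norm{a_j}_2+\nu_j+\frac{\norm{a_j}_2^2}{nT^2\nu_j}+\sum_{\text{resolutions, rounds}}B_j\omega_j\hat k_j,
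\qquad p_j=\min(1,\Lambda\pi_j).
\]
Appendix~\ref{app:lev} computes all the estimates in time $\tO(c(m+nT))$, with failure probability at most $\zeta$.
From now on we condition on correct estimates.

\begin{lemma}\label{lem:weights}
We have $\sum_j\pi_j=\tO(nT)$, and $B_jh_j(\sigma_j(s))\le4s\pi_j$ for all $j$ and $s$.
\end{lemma}

\begin{proof}
The first three terms of $\pi_j$ sum to $O(nT)$. Now fix a round. Since $\sum_j\omega_jk_j\le n+1$, the columns with
$\beta_j\le T$ contribute at most $T(n+1)$ to $\sum_jB_j\omega_jk_j$. For the other columns, let $M_0$ be the leading
$n\times n$ block of $M$. Block inversion gives
\[
k_j=a_j^\top M_0^{-1}a_j+\frac{(\bar a_j^\top\xi^\circ)^2}{\xi^{\circ\top}M\xi^\circ},
\]
where $\xi^\circ$ minimizes $\xi^\top M\xi$ subject to $\xi_{n+1}=1$. The second terms have $\omega$-weighted sum at
most $1$, so they contribute at most $4nT$. When $\beta_j>T$, we have
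$B_j\omega_j\le1/(d_j+\sigma_j)\le1/(T\nu_j+s\norm{a_j}_2)$. So the first terms contribute at most
\[
\sum_{i,j}\frac{a_{ij}^2(v_{0,i}+s)}{T\nu_j+s\norm{a_j}_2}
\le\frac1T\sum_iv_{0,i}\sum_j\frac{a_{ij}^2}{\nu_j}+\sum_j\norm{a_j}_2\le4nT .
\]
This proves the first claim.

The value $\sigma_j$ never falls below $s\norm{a_j}_2$, so in some round it shrinks by a factor of at most two. At
the start of that round, either $\sigma_j\le2s\norm{a_j}_2$ or $\sigma_j^2\le4s\hat k_j$. In the first case
$B_jh_j(\sigma_j)\le\sigma_j\le2s\pi_j$. In the second case $B_jh_j(\sigma_j)=B_j\omega_j\sigma_j^2\le4s\pi_j$. Later
rounds do not increase $\sigma_j$.
\end{proof}

Part 1 of Lemma~\ref{lem:sample} now follows from Chernoff bounds. The expected number of nonzero weights is
$\tO(nT)$. The sums $\sum_j\chi_j\nu_j$ and $\sum_j\chi_ja_{ij}^2/(nT^2\nu_j)$ have mean at most $\vartheta$, and their
random terms are at most $1/\Lambda$. So each exceeds $(1+\gamma)\vartheta$ with probability
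$\exp(-\Omega(\gamma^2\Lambda))$. The third condition of Definition~\ref{def:obj} is unaffected by reweighting.

\subsection{Covering the sublevel sets}

Let $\Xi(y)=\sum_jf_j((1-\rho)z_j(y))+H^2(y,v_0)\le10nT$. For each power of two $\tau\in[\zeta,20nT]$, put
\[
K_\tau=\{0\}\cup\{\xi(y):y\in\Delta,\ \Xi(y)\le\tau\}.
\]

\begin{lemma}\label{lem:cover}
For every resolution $s\le512\tau$, the set $K_\tau$ has a partition into $\exp(\tO(\tau/s))$ cells such that
$|\bar a_j^\top(\xi-\xi')|\le\sigma_j(s)$ for all $j$ whenever $\xi$ and $\xi'$ share a cell. For $s=512\tau$ there is
only one cell.
\end{lemma}

\begin{proof}
By \eqref{eq:sandwich}, $h_j(z)\le4h_j((1-\rho)z)\le8f_j((1-\rho)z)$. By subadditivity, any $\xi,\xi'\in K_\tau$ satisfy
\begin{equation}\label{eq:diff}
\sum_jh_j(\bar a_j^\top(\xi-\xi'))\le32\tau .
\end{equation}

We first partition by coordinates. For $\xi=\xi(y)$, let $e_i=\sqrt{y_i}-\sqrt{v_{0,i}}$, and for $\xi=0$ let $e=0$.
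Call $i$ \emph{large} if $e_i^2>s$. There are at most $\tau/s$ large coordinates, and every other coordinate satisfies
$\xi_i^2=e_i^2(2\sqrt{v_{0,i}}+e_i)^2\le5e_i^2(v_{0,i}+s)$. Group the points by their set of large coordinates and the
values $\lfloor y_i/s\rfloor$ on that set. This gives at most $(1+n+n/s)^{\tau/s}$ cells, and one cell if $s>\tau$. Two
points in one cell satisfy
\begin{equation}\label{eq:ridge}
\sum_{i\le n}\frac{(\xi_i-\xi_i')^2}{v_{0,i}+s}\le\tau+20\tau .
\end{equation}

We now refine the partition once per round. The invariant is that $|\bar a_j^\top(\xi-\xi')|\le\sigma_j$ within each
cell, which holds for the starting values. Fix a representative $\xi'$ of a cell, and let $x=\xi-\xi'$ for $\xi$ in the
cell. The invariant gives $\omega_j(\bar a_j^\top x)^2\le h_j(\bar a_j^\top x)$. So \eqref{eq:diff} and \eqref{eq:ridge}
give $x^\top Mx\le53\tau+s/8$.

We encode $x$ by the perceptron argument, as in~\cite{Zha02}. While some $j$ has $|\bar a_j^\top x|>\frac12\sqrt{sk_j}$,
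take the first such $j$, record it with the sign of $\bar a_j^\top x$, and subtract
$\mathrm{sign}(\bar a_j^\top x)\cdot\frac12\sqrt{s/k_j}\,M^{-1}\bar a_j$ from $x$. Each subtraction lowers $x^\top Mx$ by
more than $s/4$. So the record has length at most $212\tau/s+\frac12\le468\tau/s$, and it is empty when $s=512\tau$. Two
points with the same record have the same total correction, so their inner products with $\bar a_j$ differ by at most
$\sqrt{sk_j}$. Splitting each cell by records therefore restores the invariant for the new values $\sigma_j$. Over all
rounds, the number of cells grows by a factor of at most $(2m+1)^{468J\tau/s}$.
\end{proof}

\subsection{A uniform lower bound on the sample}

\begin{proof}[Proof of Lemma~\ref{lem:sample}, part 2]
Fix $\tau$. Replace the partition at each resolution $s\le512\tau$ by its common refinement with those at the larger
resolutions. The partitions are now nested, and they still have $\exp(\tO(\tau/s))$ cells. They do not depend on $\chi$
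or $\Lambda$.

Consider $y$ with $\Xi(y)\le\tau$, and write $z_j=z_j(y)$. Let $m_j(s)$ be the infimum of $f_j(\bar a_j^\top\xi)$ over
the cell of $\xi(y)$ at resolution $s$. With $\kappa=12/\rho^2$, we claim that
\begin{equation}\label{eq:margin}
f_j((1-\rho)z_j)-\kappa s\pi_j\le m_j(s)\le f_j(z_j).
\end{equation}
The upper bound is immediate. If $\sigma_j(s)\le\rho|z_j|$, then throughout the cell $\bar a_j^\top\xi$ has the sign of
$z_j$ and magnitude at least $(1-\rho)|z_j|$, so $m_j(s)\ge f_j((1-\rho)z_j)$. Otherwise, \eqref{eq:sandwich} and
Lemma~\ref{lem:weights} give $f_j(z_j)\le3B_jh_j(\sigma_j(s))/\rho^2\le\kappa s\pi_j$, and the lower bound is trivial.

Define $E_j(512\tau)=0$, and for smaller resolutions define
\[
E_j(s)=\min\bigl(m_j(s),\,E_j(2s)+\kappa s\pi_j\bigr).
\]
The single top cell contains $0$, so $E_j(512\tau)=m_j(512\tau)$. By induction, \eqref{eq:margin} holds with $E_j$ in
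place of $m_j$. Since $m_j(s)\ge m_j(2s)\ge E_j(2s)$, the increments $e_j(s)=E_j(s)-E_j(2s)$ lie in $[0,\kappa s\pi_j]$.
They depend only on the cell of $\xi(y)$ at resolution $s$.

For a fixed cell, the variables $\chi_je_j(s)$ are independent and nonnegative. Each is either constant or at most
$\kappa s/\Lambda$. Applying $e^{-x}\le1-x+x^2/2$ with $\alpha=\rho\Lambda/(\kappa s)$ gives
$\E\exp(-\alpha\chi_je_j(s))\le\exp(-\alpha(1-\rho)e_j(s))$. By Markov's inequality,
\[
\Pr\Bigl[\sum_j\chi_je_j(s)<(1-\rho)\sum_je_j(s)-\frac{\rho\tau}{2I}\Bigr]
\le\exp\Bigl(-\frac{\rho^4\Lambda}{24I}\cdot\frac\tau s\Bigr).
\]
Since $\tau/s\ge1/512$, a polylogarithmic $\Lambda$ permits a union bound over all $\tau$, $s$ and cells, with total
failure probability at most $\zeta$.

Suppose that no failure occurs. Given $y\in\Delta$, take the smallest $\tau\ge\Xi(y)$, so that $\tau\le2\Xi(y)+2\zeta$.
Summing over resolutions,
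\begin{align*}
\sum_j\chi_jf_j(z_j)\ge\sum_j\chi_jE_j(\zeta)
&\ge(1-\rho)\sum_jf_j((1-\rho)z_j)-\kappa\zeta\sum_j\pi_j-\frac{\rho\tau}2\\
&\ge(1-2\rho)\sum_jf_j((1-\rho)z_j)-\rho H^2(y,v_0)-N^{O(1)}\zeta .
\end{align*}
By convexity, $(1-2\rho)f_j((1-\rho)z)\ge f_j((1-3\rho)z)\ge f_j((1-\frac\gamma2)z)$. So \eqref{eq:sample} holds with
$\err=N^{O(1)}\zeta$. On the failure events, which have total probability at most $2\zeta$, it holds with $\err=8nT$.
\end{proof}

\appendix
\section{Missing proofs from Sections~\ref{sec:reg} and~\ref{sec:sample}}\label{app}

\subsection{Proof of Lemma~\ref{lem:huber}}\label{app:huber}

By translating and rescaling, assume that $o_j=0$ and $\nu_j=1$. Write $q=q_j$ and $\beta=d_j=1+|q|$. Since
$\phi''(q+z)\ge(\beta+|z|)^{-2}$, integrating twice gives $f_j(z)\ge\phi(z/\beta)$. The lower bound then follows from
$\phi(x)\ge x^2/(2+2|x|)$.

If $q$ and $q+z$ have the same sign, then $|\phi'(q+z)-\phi'(q)|=|z|/(\beta(1+|q+z|))$. Otherwise $|q|,|q+z|\le|z|$,
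and this difference is at most $2|z|/(1+|z|)\le2|z|/\beta$. Hence $f_j(z)\le\min(z^2/\beta,2|z|)\le3U_j(z)$. Finally,
for $|z|\le\beta/2$ we have $\phi''(q+z)\le4/\beta^2$, so $f_j(z)\le2z^2/\beta^2\le3U_j(z)/\beta$. \qed

\subsection{Proof of Lemma~\ref{lem:scalar}}\label{app:scalar}

On the given interval, the second factor of $R$ is between $1$ and $O(L)$. Write $S(x)=(x-x^*)^2M(x)$, where $M(x)\le1$
is the average of $\phi''$ between $x$ and $x^*$. We first show that $M(x)$ changes by at most a constant factor when
$x$ moves by at most $\beta/2$. For this claim we may assume that $x^*\ge0$. With $x^-=\max(-x,0)$ and the convention
$0/0=0$,
\[
M(x)=\frac{1+2x^-x^*/(x^-+x^*)}{(1+|x|)(1+x^*)} .
\]
The numerator is within a factor of two of $\min(1+x^-,1+x^*)$. Such a move changes each of $1+|x|$ and $1+x^-$ by a
factor of at most two, which proves the claim.

If $|x-x^*|\le\beta/2$ then $M(x)\le4/\beta^2$, and otherwise $|x'-x|\le|x-x^*|$. In both cases
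\[
S(x')=O\Bigl(S(x)+\frac{(x'-x)^2}{\beta^2}\Bigr),\qquad\text{where}\quad
\frac{(x'-x)^2}{\beta^2}\le2\lambda^2\min\Bigl(1,\frac{(p-x)^2}{\beta^2}\Bigr)+2(p-\hat p)^2 .
\]
So the lemma holds whenever $S(x)$ is at most a constant times the bracket in its statement, plus
$N^{O(1)}(p-\hat p)^2$. This covers $x=x^*$. By reflection, assume now that $x<x^*$, and let $w=\min(\beta,x^*-x)$. The
same criterion covers the following three cases.
\begin{itemize}
\item Suppose that $p<x+w/2$. Then $p_1,p_2\le x+w/2$. Both $D(x^*;\cdot)$ and $D(\cdot;x^*)$ decrease on
$(-\infty,x^*]$, so $D(x^*;p_1)+D(p_2;x^*)\ge S(x+w/2)=\Omega(S(x))$.
\item Suppose that $p\ge x+w/2$ and $\hat p<x+w/4$. Then $S(x)\le(x^*-x)^2\le N^6w^2\le16N^6(p-\hat p)^2$.
\item Suppose that $x'>x^*$. Then $x^*-x\le x'-x\le\beta/2$, so $S(x)\le4(x'-x)^2/\beta^2$.
\end{itemize}
In the remaining case $x+\lambda w/4\le x'\le x^*$, so neither factor of $R$ increases. If $w=x^*-x$, then the formula
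$S(x)=(x^*-x)(\phi'(x^*)-\phi'(x))$ gives $S(x')\le(1-\lambda/4)S(x)$. If $w=\beta$, then
$\slog(x')-\slog(x)\ge\lambda/8$, so the second factor loses an $\Omega(\lambda/L)$ fraction of its value. \qed

\subsection{Proof of Lemma~\ref{lem:base}}\label{app:base}

Split the $j$th summand into $\lceil\norm{a_j}_\infty\rceil$ equal parts. This preserves $F$, its scale and its mass.
Afterwards $\norm{a_j}_\infty\le1$, and by \eqref{eq:colsum} there are at most $m+2nT$ columns. The conjugate $g_j^*$ is
$\nu_j$-strongly convex with domain $(-1,1)$. Let $Q=F+r$, and define
\[
y(x)=\soft\Bigl(-b-\sum_jx_ja_j\Bigr),\qquad
P(x)=\log\sum_i\exp\Bigl(-b_i-\sum_jx_ja_{ij}\Bigr)+\sum_jg_j^*(x_j).
\]
Weak duality says that $P(x)+Q(y)\ge0$ for all $x$ and $y$. For $y=y(x)$ we have $P(x)+Q(y)=\sum_j\mathrm{gap}_j$,
where $\mathrm{gap}_j=g_j(a_j^\top y)+g_j^*(x_j)-x_ja_j^\top y$. The total gap thus bounds both $P(x)-\min P$ and
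$Q(y)-\min Q$. We start from $x_j=g_j'(a_j^\top\mathbf 1/n)$, where the total gap is at most $8nT$.

At a point $x$, let $\kappa_j=1+60\sum_iy_ia_{ij}^2/\nu_j$. Then $\sum_j\kappa_j\le\Gamma:=m+2nT+120nT^2$. Pick $j$ with
probability proportional to $\kappa_j$, and add $e/\kappa_j$ to $x_j$, where $e=g_j'(a_j^\top y)-x_j$. Along this move
each $y_i$ grows by a factor of at most $\exp(4)<60$. So the first term of $P$ changes by at most
\[
-\frac{e\,a_j^\top y}{\kappa_j}+\frac{(\kappa_j-1)\nu_je^2}{2\kappa_j^2}.
\]
By strong convexity, the second term changes by at most
\[
\frac{g_j^*(x_j+e)-g_j^*(x_j)}{\kappa_j}-\frac{(\kappa_j-1)\nu_je^2}{2\kappa_j^2}.
\]
These bounds sum to $-\mathrm{gap}_j/\kappa_j$. Hence $P$ decreases in expectation by at least the total gap divided by
$\Gamma$. It follows that $\E[P-\min P]$ contracts by a factor of $1-1/\Gamma$ per step, and that the total gap is at
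most $\Gamma(P-\min P)$. After $\tO(\Gamma)$ steps, $\E H^2(y(x),u_F)\le\E[Q(y(x))-\min Q]\le\zeta$.

We implement the sampling as in \cite[Section~3.5]{ST18}. The distribution of $j$ is a mixture of two parts. The first is
uniform. The second picks $i$ proportionally to $y_i\sum_ja_{ij}^2/\nu_j$, and then $j$ proportionally to
$a_{ij}^2/\nu_j$. We store the unnormalized values $y_i$ and these row weights in binary trees of partial sums. A step
changes at most $c$ leaves in each tree, so it costs $\tO(c)$. Since $T\le T_0$, we have $\Gamma=\tO(m+nT)$. \qed

\subsection{Estimating the values $k_j$}\label{app:lev}

We follow Spielman and Srivastava~\cite{SS11}. The definition of $M$ gives a factorization $M=VV^\top$ with
$\nnz(V)=O(mc+n)$, and $k_j=\norm{V^\top M^{-1}\bar a_j}_2^2$. A random sign projection to $\tO(1)$ dimensions preserves
all these squared norms within a factor of $1\pm\frac1{10}$, except with probability $\zeta^2$. So it suffices to solve
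$\tO(1)$ linear systems in $M$. The eigenvalues of $M$ lie between $\zeta^{O(1)}$ and $\zeta^{-O(1)}$, so relative
accuracy $\zeta^{O(1)}$ is enough.

Eliminating the last coordinate reduces a system in $M$ to two systems in its leading block $M_0$. After diagonal scaling,
$M_0$ becomes $\mathrm{Id}+CC^\top$, where $C_{ij}=a_{ij}\sqrt{\omega_j(v_{0,i}+s)}$. Since
$\omega_j\le1/(T(\nu_j+s\norm{a_j}_2))$,
\[
\norm C_F^2\le\frac1T\Bigl(\sum_iv_{0,i}\sum_j\frac{a_{ij}^2}{\nu_j}+\sum_j\norm{a_j}_2\Bigr)\le4nT .
\]
We use the identity $(\mathrm{Id}+CC^\top)^{-1}=\mathrm{Id}-C(\mathrm{Id}+C^\top C)^{-1}C^\top$. For a positive definite
matrix $Z$, coordinate descent with probabilities $Z_{jj}/\mathrm{tr}\,Z$ contracts the expected squared error in the
$Z$-norm by a factor of $1-\lambda_{\min}(Z)/\mathrm{tr}\,Z$ per step~\cite{LL10}. For $Z=\mathrm{Id}+C^\top C$ we have
$\lambda_{\min}(Z)\ge1$ and $\mathrm{tr}\,Z\le m+4nT$. A step costs $\tO(c)$ if we maintain the product of $C$ with the
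iterate. So each system is solved in time $\tO(c(m+nT))$, except with probability $\zeta^2$. A union bound over the
$\tO(1)$ projections and systems completes the proof. \qed

\end{document}
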